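\documentclass[12pt, twoside, leqno]{article}

\usepackage{amsmath,amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\baselineskip=17pt

\title{Random groups at densities above $1/4$\\ are not virtually left-orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that at any density $d>\frac14$, with overwhelming probability, no finite index subgroup of a random group in the Gromov density model has a non-trivial left-orderable quotient, and every action of such a subgroup on the circle by homeomorphisms has finite image. The same holds for all groups measure equivalent to the random group. These results follow from a fixed point theorem for measurable cocycles, whose threshold density is exactly $\frac14$.
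\end{abstract}

\section{Introduction}

The groups studied here come from Gromov's density model.

\begin{defin}[cf. {\cite[Section 9.B]{gromov93}}, \cite{ollivier05}]
Fix $n\geq2$ and $d\in(0,1)$, and put $q=2n-1$. Write $R_k$ for the set of reduced words of length $k$ in the generators of the free group $F_n$. A \emph{random group at density $d$, at length $L$} is the quotient $G$ of $F_n$ by a tuple $R$ of $\lfloor q^{dL}\rfloor$ independent, uniformly distributed elements of $R_L$. A property holds \emph{with overwhelming probability} (\emph{w.o.p.}) if its probability tends to $1$ as $L\to\infty$.
\end{defin}

Many authors draw the relators from the cyclically reduced words instead. Our proofs cover both conventions. For $d<\frac12$ the group $G$ is w.o.p.\ infinite, hyperbolic and torsion-free \cite{gromov93,ollivier05}.

A group is \emph{left-orderable} if it carries a total order invariant under left multiplication. For countable groups this is equivalent to embedding in $\Homeo_+(\R)$ \cite[Section 1.1.3]{deroin14}. Orlef \cite{orlef17} proved that at every density a random group has w.o.p.\ no non-trivial left-orderable quotient, and he treated the triangular model in \cite{orlef21}. His motivation was the conjecture of Gromov that random groups do not act on compact manifolds.

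Orlef's theorem does not pass to subgroups of finite index. For $d<\frac16$ a random group is cubulated \cite{ow11}, so a finite index subgroup embeds in a right-angled Artin group \cite{agol13}, and such groups are orderable \cite{dt92}. Lattices in higher rank simple Lie groups behave differently: their rigidity in dimension one \cite{bm99,ghys99,dh20} is shared by all their finite index subgroups. We show that random groups have this stronger rigidity once the density exceeds $\frac14$.

Recall that two countable groups are \emph{measure equivalent} if they have commuting measure preserving actions on a non-zero standard measure space, each with a fundamental domain of finite measure. Every group is measure equivalent to its finite index subgroups.

\begin{thm}\label{main}
Let $d>\frac14$. A random group $G$ at density $d$ has w.o.p.\ the following property. If $\Lambda$ is a finite index subgroup of $G$, or any countable group measure equivalent to $G$, then
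\begin{enumerate}[\upshape(i)]
\item $\Lambda$ has no non-trivial left-orderable quotient;
\item every homomorphism $\Lambda\to\Homeo(S^1)$ has finite image.
\end{enumerate}
\end{thm}

In particular, every action of $\Lambda$ by homeomorphisms on a one-dimensional manifold with finitely many components has finite image. No regularity is assumed, and there is no bound on the index in terms of $L$.

Theorem \ref{main} comes from a statement about cocycles. Let $G$ act on a standard probability space $(Y,m)$, preserving $m$, and let $X$ be $\R$ or $S^1$. A \emph{cocycle} is a measurable map $\alpha\colon G\times Y\to\Homeo_+(X)$ with $\alpha(gh,y)=\alpha(g,hy)\alpha(h,y)$. A \emph{section} is a measurable map $f\colon Y\to X$, and a \emph{family of measures} is a measurable map from $Y$ to the probability measures on $X$. Null sets are ignored throughout. The group acts on sections, and likewise on families of measures, by
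\[
(gf)(gy)=\alpha(g,y)f(y).
\]

\begin{thm}\label{cocycle}
Let $d>\frac14$. A random group at density $d$ has w.o.p.\ the following property. Over every probability measure preserving action,
\begin{enumerate}[\upshape(i)]
\item every cocycle into $\Homeo_+(\R)$ has an invariant section;
\item every cocycle into $\Homeo_+(S^1)$ has an invariant family of measures.
\end{enumerate}
\end{thm}

Part (ii) is an analogue for random groups of a theorem of Witte and Zimmer \cite{wz01} on higher rank Lie groups. Part (i) fails w.o.p.\ at every density $d<\frac14$. This follows from Lemma \ref{sharp} below and from Ashcroft's theorem \cite{ashcroft22} that random groups with cyclically reduced relators do not have Property (T) at these densities.

We do not address Theorem \ref{main} for $\frac16\leq d\leq\frac14$. We also do not know whether $G$ has any finite quotients of order greater than $2$ when $\frac14<d<\frac12$. The content of Theorem \ref{cocycle} does not depend on the answer.

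The closest earlier obstruction for finite index subgroups comes from Property (T), established for $d>\frac13$ in \cite{zuk03,kk13}. By a theorem of Navas \cite{navas02}, it rules out infinite groups of circle diffeomorphisms of class $C^{1+\tau}$ with $\tau>\frac12$. That argument needs derivatives, and ours does not. On the way we obtain Property (T) for $d>\frac14$. It serves only as a tool, and we make no claim of priority for it.

Our only probabilistic input is in the spirit of \.Zuk's criterion \cite{zuk03}: two adjacent subwords of a random relator, each a little longer than $\frac L4$, behave like the two halves of a uniformly random reduced word. For the line, we deduce that comparisons of points cannot distinguish a random walk of length about $L$ from one twice as long. A second moment computation then shows that every section is somewhere below most of its translates. This computation is a quantitative version of the fact that symmetric walks on the line without fixed points have no stationary probability measure (see \cite{dknp13}). A monotone iteration, however, produces a section without this feature. For the circle, we take a stationary family of measures and compare its translates using Watson's distance \cite{watson61}. Every relator gives a quadrilateral in a Hilbert space. Three of its corners force the squared distance to double between two word lengths of ratio less than $2$, which concavity forbids.

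Section \ref{s:cocycles} contains the facts on cocycles that hold for all groups, and derives Theorem \ref{main} from Theorem \ref{cocycle}. Section \ref{s:mixed} introduces well mixed relators. Sections \ref{s:line} and \ref{s:circle} treat the line and the circle. Appendix \ref{app} shows that random relators are well mixed.

\section{Cocycles}\label{s:cocycles}

Consider first a cocycle of a countable group $G$ into $\Homeo_+(\R)$. For sections $f,f'$ we write $m(f\leq f')$ for the measure of $\{y: f(y)\leq f'(y)\}$. This number does not change when both sections are translated by the same element of $G$. For a finitely supported signed measure $\kappa$ on $G$ put
\[
\|\kappa\|_o=\sup_{f,f'}\Big|\sum_g\kappa(g)\,m(gf\leq f')\Big|.
\]
This is a seminorm, bounded by the $\ell^1$-norm. If $\rho$ is a probability measure, then the convolution $\kappa\rho$ satisfies
\begin{equation}\label{contract}
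\|\kappa\rho\|_o\leq\|\kappa\|_o,
\end{equation}
because a translate of a section is again a section.

The next lemma is a form of Perron's method.

\begin{lem}\label{perron}
Let $K$ be a finitely supported symmetric probability measure on $G$. There is a section $f$ such that for almost every $y$
\[
K\{g:(gf)(y)\leq f(y)\}\geq\tfrac13.
\]
\end{lem}

\begin{proof}
Start from any section $f_0$. Let $f_{j+1}(y)$ be the maximum of $f_j(y)$ and of the least $x$ with $K\{g:(gf_j)(y)\leq x\}\geq\frac13$. The sections $f_j$ increase to a limit $f$ with values in $\R\cup\{+\infty\}$. Put $Y_\infty=\{f=+\infty\}$. If this set is null, then $f$ is as required. Indeed, for given $y$, one and the same set of elements $g$, of mass at least $\frac13$, satisfies $(gf_j)(y)\leq f_{j+1}(y)$ for infinitely many $j$, and we pass to the limit.

Let $t_j(y)$ be the largest $i\leq j$ with $f_i(y)>f_{i-1}(y)$, or $0$ if there is none. Call a pair $(y,g)$ \emph{$j$-ascending} if either $(gf_j)(y)>f_j(y)$, or these two numbers are equal and $t_j(g^{-1}y)<t_j(y)$. The involution $(y,g)\mapsto(g^{-1}y,g^{-1})$ preserves $m\times K$ and sends ascending pairs to non-ascending ones. So the ascending pairs with both $y$ and $g^{-1}y$ in $Y_\infty$ have measure at most $\frac12m(Y_\infty)$. A pair with $y\in Y_\infty$ and $g^{-1}y\notin Y_\infty$ is $j$-ascending for only finitely many $j$.

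Now suppose $t_j(y)=i\geq1$. The elements $g$ with $(gf_{i-1})(y)\geq f_i(y)=f_j(y)$ have mass greater than $\frac23$. For each of them $(y,g)$ is $j$-ascending, since the equality $(gf_j)(y)=f_j(y)$ forces $t_j(g^{-1}y)\leq i-1$. Every $y\in Y_\infty$ has $t_j(y)\geq1$ for large $j$. Letting $j\to\infty$ we get $\frac23m(Y_\infty)\leq\frac12m(Y_\infty)$, so $Y_\infty$ is null.
\end{proof}

\begin{lem}\label{sharp}
A countable group without Property (T) has a cocycle into $\Homeo_+(\R)$ with no invariant section.
\end{lem}

\begin{proof}
Such a group has an unbounded $1$-cocycle $b$ in an orthogonal representation \cite[Theorem 2.12.4]{bhv08}. Over the associated Gaussian action \cite[Appendix A.7]{bhv08}, $b$ defines a cocycle into the translations of $\R$, and the translation length for $g$ is a centred Gaussian variable of variance $\|b(g)\|^2$. An invariant section would write each of these variables as a difference of two variables with one fixed law. Their laws would then form a tight family, which is impossible as $b$ is unbounded.
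\end{proof}

Assuming Theorem \ref{cocycle}, and Property (T) from Proposition \ref{kernel}, we can prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be a space witnessing the measure equivalence of $G$ and $\Lambda$, and let $\Lambda$ act on $X=\R$ or $X=S^1$ by orientation preserving homeomorphisms. The group $G$ acts on $Y=\Lambda\backslash\Omega$ preserving a finite measure. Identifying $Y$ with a fundamental domain gives a cocycle into $\Lambda$, hence into $\Homeo_+(X)$. By Theorem \ref{cocycle} it has an invariant family of measures. This family extends to a $\Lambda$-equivariant and $G$-invariant map on $\Omega$. Averaging that map over $G\backslash\Omega$ gives a $\Lambda$-invariant probability measure $\nu$ on $X$.

If $X=\R$, the least median of $\nu$ is fixed by $\Lambda$. Every non-trivial action on $\R$ restricts to an action without a global fixed point on some open interval. Hence $\Lambda$ has no non-trivial orientation preserving action on $\R$, which proves (i).

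For (ii) we may pass to a subgroup of index at most $2$ and assume that the orientation is preserved. Since $\nu$ is invariant, the rotation number is a homomorphism $\Lambda\to\R/\Z$ whose kernel fixes the support of $\nu$ pointwise. Property (T) is invariant under measure equivalence \cite[Corollary 1.4]{furman99}, so $\Lambda$ has finite abelianization and this kernel has finite index. The kernel is thus measure equivalent to $G$. It acts on the complement of a fixed point, which is a line, so it acts trivially by (i).
\end{proof}

\section{Well mixed relators}\label{s:mixed}

From now on we fix $d>\frac14$ and a number $\theta$ with $\frac14<\theta<\min(d,\frac13)$, and we put
\[
\ell=\lfloor\theta L\rfloor,\qquad \lambda=L^{-3}.
\]
The letters $C$ and $c$ denote positive constants depending only on $n$ and $\theta$, and $L$ is assumed to be large in terms of $n$ and $\theta$. We write $N_k$ for the uniform probability measure on $R_k$, and also for its image in $G$.

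\begin{defin}\label{mixeddef}
Let $1\leq j,k\leq\ell$ and $0\leq i\leq L-j-k$. For $u\in R_j$ and $v\in R_k$, let $D(u,v)$ be the proportion of relators whose letters in positions $i+1,\ldots,i+j+k$ spell $uv$, minus $N_{j+k}(uv)$. (Both terms vanish if $uv$ is not reduced.) We call $R$ \emph{well mixed} if for all such $i,j,k$ the matrix $D$ has operator norm at most $\lambda(|R_j||R_k|)^{-1/2}$, and its row sums and column sums are bounded in absolute value by $\lambda/|R_j|$ and $\lambda/|R_k|$ respectively.
\end{defin}

\begin{prop}\label{random}
A random tuple of relators at density $d$ is w.o.p.\ well mixed.
\end{prop}

This is proved in Appendix \ref{app}. In the rest of the paper $G$ is any group presented by a well mixed tuple, and no further randomness of $R$ is used. The symbol $\avg$ denotes the uniform average over $u\in R_j$ or $v\in R_k$.

\begin{lem}\label{tests}
Every matrix $D$ from Definition \ref{mixeddef}, and its transpose, has the following properties.
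\begin{enumerate}[\upshape(a)]
\item If $\beta$ is a bounded bilinear form on a real Hilbert space, then
\[
\Big|\sum D(u,v)\beta(x_u,y_v)\Big|\leq\lambda\|\beta\|\,(\avg\|x_u\|^2)^{1/2}(\avg\|y_v\|^2)^{1/2}.
\]
\item If $t_u\geq0$, then $|\sum D(u,v)t_u|\leq\lambda\avg t_u$ and $\sum|D(u,v)|t_u\leq3\avg t_u$.
\item If $x_u,y_v$ are real numbers, then $|\sum D(u,v)\mathbf 1[y_v\leq x_u]|\leq C\lambda L$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the operator norm bound, applied to Hilbert space valued vectors. Part (b) follows from the bound on row sums, since $D$ is the difference of two non-negative matrices.

For (c), replace the numbers by their ranks, written in binary with at most $CL$ digits. Then $y_v\leq x_u$ holds if the ranks are equal, or if at the first digit where they differ $x_u$ has $1$ and $y_v$ has $0$. For a given digit, the indicator of the latter event is an inner product of two vectors, one depending on $u$ and the other on $v$. Each of them is either zero or the basis vector indexed by the preceding digits. The indicator of equality is also an inner product of unit vectors. Apply (a) to each of these indicators.
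\end{proof}

Put $P=N_1$, $p=q/(q+1)$ and $p'=1-p$. For $k\geq1$ we have
\begin{equation}\label{rec}
PN_k=pN_{k+1}+p'N_{k-1}.
\end{equation}
In particular every $N_k$ is a polynomial in $P$. Let $Q=\frac12(1+P)$, and let $(X_t)$ be the random walk on $F_n$ with step distribution $Q$, started at the identity. Given its length, $X_t$ is uniformly distributed. Away from the identity the increments of $|X_t|$ have mean $\sigma=\frac12(p-p')>0$, and the number of visits to the identity has a geometric tail. Azuma's inequality therefore gives
\begin{equation}\label{speed}
\P\big(\big||X_t|-\sigma t\big|>s\big)\leq Ce^{-cs^2/t}\qquad(0<s\leq t).
\end{equation}
We set $T=\lfloor L/(2\sigma)\rfloor$ and $K=Q^{T+1}$. This is a symmetric probability measure with finite support.

\begin{prop}\label{kernel}
\begin{enumerate}[\upshape(a)]
\item For every cocycle into $\Homeo_+(\R)$ we have $\|K-K^2\|_o\leq C/L$.
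\item In every unitary representation of $G$ without non-zero invariant vectors, $K$ has norm at most $C/L$. In particular $G$ has Property (T).
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eps=\theta-\frac14$ and $|k-\frac L2|\leq\eps L$, so that $k\leq2\ell$ and $L-k\leq2\ell$. Put $\kappa_k=N_k-N_{L-k}$. Let $\pi_k$ be the distribution in $G$ of the prefixes of length $k$ of the relators, and $\pi'_k$ that of the inverses of their suffixes of length $k$. Since relators are trivial in $G$, we have $\pi_k=\pi'_{L-k}$.

Split a word of length $k$ as $uv$ with $|u|,|v|\leq\ell$. We have $m(uvf\leq f')=m(vf\leq u^{-1}f')$. Applying Lemma \ref{tests}(c) at each $y\in Y$ and integrating, we get $\|\pi_k-N_k\|_o\leq C\lambda L$. The same holds for $\pi'_{L-k}$, so
\begin{equation}\label{ord}
\|\kappa_k\|_o\leq CL^{-2}.
\end{equation}

Next let $\xi$ be a vector in a unitary representation. Then $\|uv\xi-\xi\|=\|x_u-y_v\|$, where $x_u=u^{-1}\xi-\xi$ and $y_v=v\xi-\xi$. By the triangle inequality, both $\avg\|x_u\|^2$ and $\avg\|y_v\|^2$ are at most $2L^2\langle(1-P)\xi,\xi\rangle$. Expand $\|x_u-y_v\|^2$ and apply Lemma \ref{tests}(a) and (b), once to prefixes and once to suffixes. This gives $|\langle\kappa_k\xi,\xi\rangle|\leq C\lambda L^2\langle(1-P)\xi,\xi\rangle$. Regarding $\kappa_k$ as a polynomial, we conclude that
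\begin{equation}\label{spec}
|\kappa_k(x)|\leq CL^{-1}(1-x)\quad\text{for all $x$ in the spectrum of $P$.}
\end{equation}

Two consequences of \eqref{rec} are
\begin{align*}
(p-p')(N_{k+1}-N_{k-1})&=P\kappa_k-p\kappa_{k-1}-p'\kappa_{k+1},\\
(1-P^2)N_k&=p'^2(N_k-N_{k-2})-p^2(N_{k+2}-N_k).
\end{align*}
So for $|k-\frac L2|\leq\eps L-2$, the element $(1-P^2)N_k$ is a linear combination, with bounded coefficients, of the elements $\kappa_j$ and $P\kappa_j$ with $|j-k|\leq2$. By \eqref{speed}, $Q^T$ is a convex combination of the measures $N_k$ in which the indices outside this range have total weight at most $Ce^{-cL}$.

Since $K(1-Q)=\frac14Q^T(1-P^2)$, the bounds \eqref{contract} and \eqref{ord} give $\|K(1-Q)\|_o\leq CL^{-2}$. Now (a) follows from
\[
K-K^2=K(1-Q)(1+Q+\cdots+Q^T).
\]
If $x\neq1$ is in the spectrum of $P$, then \eqref{spec} gives $(1+x)|N_k(x)|\leq C/L$ for $k$ in the range above, while $|N_k(x)|\leq1$ for all $k$. Hence $K(x)=\frac12(1+x)Q^T(x)$ has absolute value at most $C/L$. The vectors fixed by $P$ are invariant, so (b) follows from the spectral theorem.
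\end{proof}

\section{Actions on the line}\label{s:line}

\begin{proof}[Proof of Theorem \ref{cocycle}(i)]
Among the invariant subsets of $Y$ over which an invariant section exists there is one of maximal measure. If its complement is not null, we restrict to the complement and normalize $m$. It is thus enough to reach a contradiction assuming that there is no invariant section over any invariant set of positive measure.

Let $f$ be the section given by Lemma \ref{perron} for the measure $K$. For $y\in Y$ let $\mu_y$ and $\mu'_y$ be the laws of $(gf)(y)$ when $g$ has law $K$ and $K^2$ respectively. Let $\varphi_y(x)=\mu_y(-\infty,x]$ and $\varphi'_y(x)=\mu'_y(-\infty,x]$.

We first show that the atoms of $\mu_y$ are small. The union of the graphs of the sections $gf$ carries a $G$-invariant measure, namely the integral over $Y$ of the counting measures on the fibres. Its $L^2$-space has no non-zero invariant vector $\zeta$. Otherwise the leftmost point at which $|\zeta(y,\cdot)|$ is maximal would define an invariant section over $\{y:\zeta(y,\cdot)\neq0\}$. Let $\xi$ be the indicator function of the graph of $f$, so that $(K\xi)(y,x)=\mu_y\{x\}$. By Proposition \ref{kernel}(b),
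\begin{equation}\label{atoms}
\int\max_x\mu_y\{x\}\,dm(y)\leq\|K\xi\|\leq C/L.
\end{equation}

Put $\Delta(y)=\sup_x|\varphi_y(x)-\varphi'_y(x)|$. The maxima of $\varphi_y-\varphi'_y$ and of $\varphi'_y-\varphi_y$ are attained at points that can be chosen measurably in $y$. Using these two sections as $f'$ in the definition of $\|\cdot\|_o$, we obtain from Proposition \ref{kernel}(a) that $\int\Delta\,dm\leq C/L$.

Now choose $y$, $g$, $h$ independently, with laws $m$, $K$, $K$. Let $\varphi^g_y$ be the distribution function of $(g\mu)_y$, and consider the random variables
\[
Z=\varphi^g_y\big((hf)(y)\big),\qquad Z_0=\varphi_y\big((hf)(y)\big).
\]
The element $g^{-1}h$ has law $K^2$, and the average of $\varphi_y^g$ over $g$ is $\varphi'_y$. Translating by $g^{-1}$ in the first of the following formulas, we find
\[
\E Z^2=\iint\varphi_y^2\,d\mu'_y\,dm,\quad
\E Z_0^2=\iint\varphi_y^2\,d\mu_y\,dm,\quad
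\E ZZ_0=\iint\varphi'_y\varphi_y\,d\mu_y\,dm.
\]
The function $\varphi_y^2$ is monotone with values in $[0,1]$, so its integrals against $\mu_y$ and $\mu'_y$ differ by at most $\Delta(y)$. Therefore
\begin{equation}\label{variance}
\E(Z-Z_0)^2=\E Z^2-\E Z_0^2-2\E(Z-Z_0)Z_0\leq3\int\Delta\,dm\leq C/L.
\end{equation}

On the other hand, let $I_y=\{x:\varphi_y(x)\leq\frac16\}$. We have $\mu_y(I_y)\geq\frac16-\max_x\mu_y\{x\}$. Consider the event that $(gf)(y)\leq(hf)(y)$ and that both points lie in $I_y$. By \eqref{atoms} and Jensen's inequality its probability is at least $\frac12(\frac16-C/L)^2$. On this event $Z_0\leq\frac16$, whereas the choice of $f$ gives
\[
Z\geq\varphi_y^g\big((gf)(y)\big)=\varphi_{g^{-1}y}\big(f(g^{-1}y)\big)\geq\tfrac13.
\]
Hence $\E(Z-Z_0)^2\geq\frac1{72}(\frac16-C/L)^2$, which contradicts \eqref{variance} for large $L$.
\end{proof}

\section{Actions on the circle}\label{s:circle}

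On the circle we need error terms that are small in comparison with an energy, which may itself be arbitrarily small. We begin with the estimate that provides them.

Put $B=(2n)^\ell$, so that $\log B\leq CL$. A \emph{profile} is a Lipschitz function $\delta$ on $\R/\Z$ with mean zero and $-1\leq\delta'\leq B$. We write $W(\delta)=\int\delta^2dx$.

\begin{lem}\label{cubic}
Let $D$ be a matrix from Definition \ref{mixeddef} or its transpose. Let $(\delta_u)$ and $(\gamma_v)$ be families of profiles, and put $\overline W=\avg W(\delta_u)+\avg W(\gamma_v)$. Then
\[
\Big|\sum D(u,v)\int\gamma_v^2\,d\delta_u\Big|\leq\frac CL\overline W,
\qquad
\Big|\sum D(u,v)\Big(\int\gamma_v\,d\delta_u\Big)^2\Big|\leq\frac CL\overline W.
\]
\end{lem}

\begin{proof}
We use the Hilbert seminorm $\|F\|_*^2=\sum_k|k||\widehat F(k)|^2$. Parseval's identity gives
\[
\Big|\int F_1\,dF_2\Big|\leq2\pi\|F_1\|_*\|F_2\|_*,\qquad
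\|F\|_*^2\leq C\int_0^{1/2}\!\!\int\frac{|F(x+h)-F(x)|^2}{h^2}\,dx\,dh.
\]
Below, $s$ and $t$ range over the integer powers of $2$. We cut a profile $\delta$ according to its amplitude:
\[
\delta^s=\operatorname{sgn}(\delta)\min\big((|\delta|-s)_+,\,s\big),\qquad
\tilde\delta^s=s^{-1}\min\big((\delta^2-s^2)_+,\,3s^2\big).
\]
Then $\delta=\sum_s\delta^s$ and $\delta^2=\sum_ss\tilde\delta^s$, uniformly and with derivatives converging in $L^1$. Let $a_s(\delta)$ be the measure of $\{|\delta|>s\}$, so that $\sum_ss^2a_s(\delta)\leq2W(\delta)$.

Each component of $\{|\delta|>s\}$ is an arc on which $\delta'$ has integral zero. Since $\delta'\geq-1$, the integral of $|\delta'|$ over this set is at most $2a_s(\delta)$. Thus each of the functions $F=\delta^s$ and $F=\tilde\delta^s$ vanishes outside a set of measure $a_s(\delta)$ and satisfies
\begin{equation}\label{pieces}
|F|\leq3s,\qquad|F'|\leq4B,\qquad\int|F'|\,dx\leq8a_s(\delta).
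\end{equation}
It follows that $\int|F(x+h)-F(x)|^2dx\leq Ca_s(\delta)\min(Bh^2,sh,s^2)$, whence
\begin{equation}\label{half}
\|F\|_*^2\leq C\,s\,a_s(\delta)\log B\leq CL\,s\,a_s(\delta).
\end{equation}

As $a_s(\delta)\leq\min(1,W(\delta)/s^2)$, summing over $s$ gives $\|\delta\|_*\leq CL^{1/2}W(\delta)^{1/4}$. The square of $\int\gamma_v\,d\delta_u$ is a bounded bilinear form in $\delta_u\otimes\delta_u$ and $\gamma_v\otimes\gamma_v$. So by Lemma \ref{tests}(a) the second sum in the statement is at most
\[
C\lambda(\avg\|\delta_u\|_*^4)^{1/2}(\avg\|\gamma_v\|_*^4)^{1/2}\leq C\lambda L^2\,\overline W,
\]
as required.

The first sum equals $\sum_{s,t}\Sigma_{s,t}$, where
\[
\Sigma_{s,t}=\sum D(u,v)\,t\int\tilde\gamma_v^t\,d\delta_u^s.
\]
Put $A_s=s^2\avg a_s(\delta_u)$ and $A'_t=t^2\avg a_t(\gamma_v)$, so that $\sum A_s+\sum A'_t\leq2\overline W$. We have three bounds:
\[
|\Sigma_{s,t}|\leq C\frac{t^2}{s^2}A_s,\qquad
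|\Sigma_{s,t}|\leq C\frac stA'_t,\qquad
|\Sigma_{s,t}|\leq C\lambda L\Big(\frac ts\Big)^{1/2}(A_s+A'_t).
\]
The first comes from \eqref{pieces} and Lemma \ref{tests}(b). The second comes from the same facts after integration by parts. The third comes from \eqref{half} and Lemma \ref{tests}(a). Use the first bound for $t\leq s/L$, the second for $s\leq t/L$, and the third for all other pairs. The total is at most $C(L^{-2}+L^{-1}+\lambda L^{3/2})\overline W$.
\end{proof}

Now fix a cocycle into $\Homeo_+(S^1)$. The families of measures form a weak$^*$ compact convex subset of the dual of $L^1(Y;C(S^1))$. Hence there is a \emph{stationary} family $\omega$, that is, one with $P\omega=\omega$. Stationarity implies
\begin{equation}\label{density}
g\omega\leq(2n)^{|g|}\omega.
\end{equation}

Let $M(y)$ be the largest mass of an atom of $\omega_y$. Then $M(y)$ is at most the average of $M(sy)$ over the letters $s$. Since $m$ is invariant, equality holds and $M$ is an invariant function. Over $\{M>0\}$, every atom of $\omega_y$ of mass $M(y)$ must then have the same mass for each $(s\omega)_y$. The uniform measures on the sets of these atoms form an invariant family. So we may assume that the measures $\omega_y$ have no atoms.

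The difference of two non-atomic probability measures on $S^1$ has a continuous primitive, unique up to an additive constant. Let $\mathcal H$ be the direct integral over $Y$ of the spaces $L^2(\omega_y)$ modulo constants, with covariance as the inner product. Define $\Phi\colon G\to\mathcal H$ by letting $\Phi(g)_y$ be the primitive of $(g\omega)_y-\omega_y$. Thus $\|\Phi(g)\|^2$ is the integrated squared Watson distance between $g\omega$ and $\omega$. We have $\Phi(1)=0$, and $\Phi$ is harmonic: the average of $\Phi(gs)$ over the letters $s$ is $\Phi(g)$. Put
\[
e(k)=\avg_{w\in R_k}\|\Phi(w)\|^2.
\]

\begin{lem}\label{tree}
Let $uv$ be a uniformly random reduced word with $|u|=j\geq1$ and $|v|=k\geq1$. Then
\[
\E\langle\Phi(uv),\Phi(u)\rangle\geq e(j),\qquad
\E\langle\Phi(u^{-1}),\Phi(v)\rangle\leq0.
\]
In particular the function $e$ is non-decreasing.
\end{lem}

\begin{proof}
Let $w_i$ be the prefix of $uv$ of length $i$, and let $d_i=\Ph(w_i)-\Phi(w_{i-1})$. Harmonicity gives $\E(d_{i+1}\mid w_i)=d_i/q$. Hence $\E\langle d_i,d_{i'}\rangle\geq0$ for all $i,i'$. This proves the first inequality and the monotonicity.

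In the same way, $\E(\Phi(v)\mid u)=-(q^{-1}+\cdots+q^{-k})\Phi(s)$, where $s$ is the first letter of $u^{-1}$. By what we have just shown, $\E\langle\Phi(u^{-1}),\Phi(s)\rangle\geq0$. This gives the second inequality.
\end{proof}

\begin{lem}\label{concave}
We have $e(\lceil L/2\rceil)\leq\big(\frac1{2\theta}+o(1)\big)e(\ell)$, where $o(1)$ tends to $0$ as $L\to\infty$, uniformly over all cocycles.
\end{lem}

\begin{proof}
Put $b(t)=\E\|\Phi(X_t)\|^2=\E e(|X_t|)$. Since $\Phi(X_t)$ is a martingale, $b(t+1)-b(t)=\E\|\Phi(X_{t+1})-\Phi(X_t)\|^2$. Translate by $X_t^{-1}$, which has the same law as $X_t$. This gives
\[
b(t+1)-b(t)=\frac12\avg_{s\in R_1}\int\E\Var_{(X_t\omega)_y}\big(\Phi(s)_y\big)\,dm(y).
\]
The measures $(X_t\omega)_y$ form a martingale, and the variance of a fixed function is concave in the measure. So these increments are non-increasing, and $b(t)/t$ is non-increasing too.

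Let $T_1=\lceil(L/2+L^{2/3})/\sigma\rceil$ and $T_2=\lfloor(\ell-L^{2/3})/\sigma\rfloor$. By \eqref{speed} and the monotonicity of $e$,
\[
e(\lceil L/2\rceil)\leq(1+o(1))\,b(T_1),\qquad b(T_2)\leq e(\ell)+o(1)\,e(T_2).
\]
For $a=\lceil2/\sigma\rceil$ the same facts give $e(T_2)\leq2b(aT_2)\leq2a\,b(T_2)$. Hence $b(T_2)\leq(1+o(1))e(\ell)$. It remains to use $b(T_1)\leq(T_1/T_2)b(T_2)$ and $T_1/T_2\to1/(2\theta)$.
\end{proof}

\begin{lem}\label{corner}
Let $D$ be a matrix from Definition \ref{mixeddef}, and let $F(u,v)$ be either $\|\Phi(uv)\|^2$ or $\langle\Phi(uv),\Phi(u)\rangle$. Then
\[
\Big|\sum D(u,v)F(u,v)\Big|\leq\frac CLe(\ell).
\]
The same holds with $F(v^{-1},u^{-1})$ in place of $F(u,v)$.
\end{lem}

\begin{proof}
Translating by $u^{-1}$ turns the families $\omega$, $u\omega$, $uv\omega$ into $u^{-1}\omega$, $\omega$, $v\omega$, and does not change the integrated covariances. Fix $y$, and use the distribution function of $\omega_y$ as a coordinate with values in $\R/\Z$. Then $\omega_y$ becomes the Lebesgue measure. By \eqref{density}, the measures $(u^{-1}\omega)_y$ and $(v\omega)_y$ become $(1+\delta_u')dx$ and $(1+\gamma_v')dx$ for some profiles $\delta_u$ and $\gamma_v$. Write $\mu=(1+\delta'_u)dx$. The two quantities $F(u,v)$ are the integrals over $Y$ of
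\[
\Var_\mu(\gamma_v-\delta_u)\qquad\text{and}\qquad\Cov_\mu(\gamma_v-\delta_u,\,-\delta_u).
\]
Using $\int\delta_u\,d\delta_u=\int\delta_u^2\,d\delta_u=0$ and integration by parts, we get $\int\delta_u\,d\mu=0$ and
\begin{align*}
\Var_\mu(\delta_u)&=W(\delta_u),\\
\Cov_\mu(\delta_u,\gamma_v)&=\int\delta_u\gamma_v\,dx-\frac12\int\delta_u^2\,d\gamma_v,\\
\Var_\mu(\gamma_v)&=W(\gamma_v)+\int\gamma_v^2\,d\delta_u-\Big(\int\gamma_v\,d\delta_u\Big)^2.
\end{align*}
By Lemma \ref{tests}(a), (b) and Lemma \ref{cubic}, each term on the right contributes at most $C\overline W/L$ to the sum against $D$. The integral of $\overline W$ over $Y$ is $e(j)+e(k)\leq2e(\ell)$. For the last assertion, repeat the argument with the transpose of $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}(ii)]
We show that $\omega$ is invariant. Split each relator as $w_3w_4w_1w_2$, where
\[
|w_4|=|w_1|=\ell,\qquad|w_3|=\lfloor L/2\rfloor-\ell,\qquad|w_2|=\lceil L/2\rceil-\ell.
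\]
Since $\frac14<\theta<\frac13$, all four lengths lie between $1$ and $\ell$. In $G$ we have $w_1w_2=w_4^{-1}w_3^{-1}$. Put
\[
\Phi_1=\Phi(w_1),\qquad\Phi_2=\Phi(w_1w_2)=\Phi(w_4^{-1}w_3^{-1}),\qquad\Phi_3=\Phi(w_4^{-1}).
\]
Let $\E_R$ denote the average over the relators. Lemma \ref{corner} and Lemma \ref{tests}(a), (b) allow us to replace the pairs $(w_1,w_2)$, $(w_3,w_4)$ and $(w_4,w_1)$ by uniformly random ones. Combined with Lemma \ref{tree}, this gives the following inequalities, each up to an error of at most $Ce(\ell)/L$:
\begin{gather*}
\E_R\|\Phi_2\|^2\leq e(\lceil L/2\rceil),\qquad
\E_R\|\Phi_1\|^2\leq e(\ell),\qquad
\E_R\|\Phi_3\|^2\leq e(\ell),\\
\E_R\langle\Phi_2,\Phi_1\rangle\geq e(\ell),\qquad
\E_R\langle\Phi_2,\Phi_3\rangle\geq e(\ell),\qquad
\E_R\langle\Phi_1,\Phi_3\rangle\leq0.
\end{gather*}
Hence, by Lemma \ref{concave},
\begin{align*}
0\leq\E_R\|\Phi_2-\Phi_1-\Phi_3\|^2&\leq e(\lceil L/2\rceil)-2e(\ell)+\frac CLe(\ell)\\
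&\leq\Big(\frac1{2\theta}-2+o(1)\Big)e(\ell).
\end{align*}
As $\theta>\frac14$, this forces $e(\ell)=0$ for large $L$, and so $e(1)=0$. For every letter $s$, the primitive of $(s\omega)_y-\omega_y$ is therefore constant on the support of $\omega_y$. By \eqref{density} it is constant everywhere. Thus $s\omega=\omega$.
\end{proof}

\appendix

\section{Random relators are well mixed}\label{app}

We use the matrix Bernstein inequality.

\begin{lem}[{\cite[Theorem 1.6]{tropp12}}]\label{bernstein}
Let $Z_1,\ldots,Z_M$ be independent random $d_1\times d_2$ matrices with $\E Z_r=0$ and $\|Z_r\|\leq\rho$. Let $V$ be the larger of $\|\sum\E Z_rZ_r^*\|$ and $\|\sum\E Z_r^*Z_r\|$. Then for $t>0$
\[
\P\Big(\Big\|\sum Z_r\Big\|\geq t\Big)\leq(d_1+d_2)\exp\Big(\frac{-t^2/2}{V+\rho t/3}\Big).
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{random}]
Fix $i,j,k$ as in Definition \ref{mixeddef}, and let $M=\lfloor q^{dL}\rfloor$. For the $r$-th relator let $E_r$ be the $R_j\times R_k$ matrix with a single entry $1$, placed at the pair $(u,v)$ that this relator spells in the given positions.

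A subword of a uniformly random reduced word is uniformly distributed. So in the model with reduced relators $\E E_r(u,v)=N_{j+k}(uv)$.

In the model with cyclically reduced relators, the number of relators with a prescribed subword of length $j+k$ in the given positions is an entry of the $(L-j-k+1)$-th power of the transition matrix of reduced words. That matrix is symmetric, has the simple eigenvalue $q$ with constant eigenvector, and has no other eigenvalues apart from $\pm1$. Since $j+k\leq\frac23L$, we get $\E E_r(u,v)=(1+O(q^{-L/3}))N_{j+k}(uv)$. We also have $N_{j+k}(uv)\leq2/(|R_j||R_k|)$. So for large $L$ this correction uses up less than half of each bound in Definition \ref{mixeddef}.

In both models put $Z_r=E_r-\E E_r$. Then $\|Z_r\|\leq2$. The matrix $\E Z_rZ_r^*$ is dominated by the diagonal matrix $\E E_rE_r^*$, whose entries are at most $2/|R_j|$, and similarly for $\E Z_r^*Z_r$. Hence $V\leq2M/\min(|R_j|,|R_k|)$. Apply Lemma \ref{bernstein} with $t=\frac12\lambda M(|R_j||R_k|)^{-1/2}$. It shows that the operator norm condition fails with probability at most
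\[
Cq^\ell\exp(-c\lambda^2Mq^{-\ell}).
\]
Applying the scalar case of Lemma \ref{bernstein} to each row sum and each column sum gives a bound of the same form for the other two conditions. There are at most $L^3$ triples $(i,j,k)$, and $\lambda^2Mq^{-\ell}$ grows exponentially in $L$ because $\theta<d$. So the total probability of failure tends to $0$.
\end{proof}

\end{document}
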